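\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\kk}{\Bbbk}
\newcommand{\A}{{\mathcal A}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\Lc}{{\mathcal L}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\M}{{\mathbb M}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\pk}{{\mathfrak p}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Tor}{{\rm Tor}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\ges}{\geqslant}
\newcommand{\les}{\leqslant}
\newcommand{\sect}[1]{\par\bigskip\medskip\centerline{\bf #1}\par\nopagebreak\bigskip\noindent}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}}
\newcommand{\pf}{\par\medskip\noindent{\it Proof.} }
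\begin{document}
\title[Linear sections of Grassmannians]
{Stable irrationality of linear sections of Grassmannians and Hopf--Stiefel numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a very general Fano linear section of codimension $c$ of the Grassmannian $\Gr(k,k{+}m)$ has even torsion order if and only if $c$ exceeds the Hopf--Stiefel number $k\circ m$, assuming $k\ges32$ and $m\ges\max(k,4096)$. Above this threshold it is therefore not stably rational. If $m$ is moreover divisible by a power of $2$ which is at least $k$, this settles the rationality problem for very general linear sections in every codimension: they are rational for $c\les m$, and stably irrational for $c>m$.
\end{abstract}
\maketitle

\sect{Introduction}
Let $\Gr(k,k{+}m)$ be the Grassmannian of $k$-dimensional subspaces of $\kk^{k+m}$, where $2\les k\les m$ and $\kk$ is an uncountable algebraically closed field of characteristic not $2$. Let $X$ be a smooth transversal intersection of $\Gr(k,k{+}m)$ with $c$ hyperplanes in the Pl\"ucker embedding, where $1\les c<km$. We call $X$ a {\it linear section of codimension} $c$. Its canonical sheaf is $\OO_X(c{-}k{-}m)$, so $X$ is not stably rational for $c\ges k+m$. On the other hand, a general $X$ is rational for $c\les m$, because the minors of a $k\times m$ matrix have degree at most one in the last row, see 2.7 below. The rationality problem thus concerns the Fano varieties with
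$$m<c<k+m.\leqno(1)$$

Let $\Tor(X)$ be the {\it torsion order} of $X$, that is, the least positive integer which annihilates the degree zero part of $\CH_0(X_L)$ for every field extension $L/\kk$. It is equal to $1$ if $X$ is stably or retract rational, see 1.1 below. The {\it Hopf--Stiefel number} is defined by
$$k\circ m:=\min\bigl\{f\ges0\ \big|\ (a+b)^f=0\ \text{ in }\ \F_2[a,b]/(a^k,b^m)\bigr\}.\leqno(2)$$
It satisfies $m\les k\circ m\les k+m-1$. It is the classical lower bound for the dimension of the target of a real bilinear map on ${\mathbb R}^k\times{\mathbb R}^m$ without zero divisors, see \cite{Hop}, \cite{St}, \cite{Sh}. Our main result is as follows.

\head{Theorem 1.} {\it Assume $k\ges32$ and $m\ges\max(k,4096)$. Let $X$ be a very general linear section of $\Gr(k,k{+}m)$ of codimension $c<k+m$. Then
$$\Tor(X)\ \text{is even}\iff c>k\circ m.\leqno(3)$$
In particular, $X$ is neither stably rational nor retract rational if $c>k\circ m$.}
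\medskip

When $k\circ m=m$, this covers the whole range (1), and we get a complete answer.

\head{Corollary 1.} {\it Let $k,m$ be as in Theorem~$1$, and assume that $m$ is divisible by a power of $2$ which is at least $k$. For a very general linear section $X$ of any codimension $c$, the following are equivalent\,$:$ $X$ is rational\,$;$ $X$ is stably rational\,$;$ $c\les m$.}
\medskip

This applies for instance to $\Gr(k,2k)$ with $k=2^t$, $t\ges12$. At the other end of (1) we have the following.

\head{Corollary 2.} {\it Let $k,m$ be as in Theorem~$1$. A very general linear section of codimension $k+m-1$ has even torsion order if and only if $\binom{k+m-2}{k-1}$ is even.}
\medskip

The last condition says that the binary expansions of $k-1$ and $m-1$ have a digit $1$ in a common place, so it holds for a set of pairs $(k,m)$ of density one.

Previous results on the stable irrationality of sections of Grassmannians mostly concern hypersurfaces of higher degree. Lange and Zhang \cite{LZ} proved that a very general complex hypersurface section of degree $d\ges4$ has even torsion order if $4\les km\les(d+1)2^{d-4}$, and Yoshino \cite{Yo} studied the case $k=2$. For hypersurfaces of projective spaces, the restriction on the dimension in Schreieder's theorem \cite{Sch} was recently removed by Hotchkiss \cite{Hot} in degree at least $5$, and by B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ} in degree $4$. These theorems do not apply to linear sections. In the range (1), the case $(k,m,c)=(2,4,5)$ is birational to a cubic threefold (see \cite{Pu}), and the very general complex one is stably irrational by \cite{EGS}. We know of no earlier stable irrationality theorem in this range for large $k$.

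One implication of (3) is elementary, and needs no hypothesis on the size of $k,m$ or on the generality of $X$. It is an analogue of Roitman's argument for complete intersections, see \cite{Roi}, \cite{CL}.

\head{Theorem 2.} {\it For any linear section $X$ of codimension $c<k+m$, the torsion order $\Tor(X)$ divides $\binom{c-1}{i}$ whenever $0\les i<k$ and $0\les c-1-i<m$.}
\medskip

The threshold in (3) depends on $k,m$ in a very irregular way. For $\Gr(k,2k)$ with $k=2^t$ ($t\ges 12$), the very general section has even torsion order throughout (1). For $k=2^t+1$ we have $k\circ k=2k-2$, and the torsion order is even only for $c=2k-1$. We do not decide whether $X$ is stably rational when $m<c\les k\circ m$. Small values of $k,m$ are not treated either, and the constants $32$ and $4096$ have not been optimized.

For the other implication we use the specialization method of Voisin \cite{Vo} and Colliot-Th\'el\`ene and Pirutka \cite{CP}. The obstruction is a symbol which is killed by subforms of its Pfister form, as in \cite{CO}, \cite{Sch}, and we work with non-proper models as in \cite{LS}. The device of giving weights to normal coordinates, so that sums of products of equations degenerate to a diagonal subform of a Pfister form, is due to \cite{BBPZ}.

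The difficulty specific to linear sections is the presence of lines. The Hessian of a hyperplane section of the Grassmannian at a singular point is a combination of $2\times2$ minors, so it vanishes on all matrices of rank one. It can be anisotropic only on a space of matrices containing none of these. We use $k\circ m$ of the equations to cut out such a space, namely the kernel of the multiplication of polynomials over a multiquadratic extension. The main point is then to diagonalize combinations of $2\times2$ minors on this kernel, see Proposition~2.4 below. The parameters of the extension must themselves be coordinates on the Grassmannian, and we obtain them without spending any further equation. This is why the threshold is exact.

Section 1 contains the facts on zero-cycles and Hopf--Stiefel numbers that we need, together with the proof of Theorem~2. Section 2 contains the degeneration and the remaining proofs.

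\head{Convention.} The empty minor $1$ is counted among the minors of a matrix, and $1$ is counted among the squarefree monomials. Rows and columns are numbered from $0$.

\sect{1. Zero-cycles and symbols}
This section gives the upper bound for the torsion order, and the obstruction used for the lower bound.

\head{1.1. Torsion order.} Let $X$ be a smooth connected projective variety over an algebraically closed field, with function field $L$. Let $p\in X(L)$ be the generic point, and $p_0$ a closed point of $X$. For a positive integer $N$, the following conditions are equivalent:
\begin{itemize}
\item[(a)] $N([p]-[p_0])=0$ in $\CH_0(X_L)$.
\item[(b)] $N\Delta_X$ is rationally equivalent to the sum of $N[X\times p_0]$ and a cycle whose support does not dominate the first factor.
\item[(c)] $N$ annihilates the degree zero part of $\CH_0$ of $X$ over every extension field.
\end{itemize}
If $X$ and the rational equivalence in (b) are defined over a subfield, then (c) holds for all extensions of that subfield. The torsion order is the least such $N$, or $\infty$ if there is none. It is unchanged by extension of algebraically closed fields, and it is $1$ for stably or retract rational varieties. See \cite{CP}, \cite{CL} for these facts.

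A very general fiber of a family over $\kk$ is isomorphic, as an abstract scheme, to the geometric generic fiber, see \cite[Lemma 2.1]{Vi}. Hence the torsion order of a very general linear section can be computed on any linear section, over an algebraically closed extension of $\kk$, whose equations have coefficients algebraically independent over $\kk$.

\head{1.2. Hopf--Stiefel numbers.} We need the following form of a known formula for $k\circ m$, see \cite{Pl}. We include the short proof.

\head{Lemma 1.2.} {\it Assume $f:=k\circ m\les k+m-2$. There is a power $q=2^s$ with $2\les q<2k$ such that, setting $k':=\lceil k/q\rceil$ and $m':=\lceil m/q\rceil$, we have}
$$f=q(k'+m'-1),\qquad\bigl(k-q(k'-1)\bigr)+\bigl(m-q(m'-1)\bigr)>q.\leqno(1.2.1)$$
\pf For any power $q$ of $2$, the elements $A=a^q$, $B=b^q$ generate a subring $\F_2[A,B]/(A^{k'},B^{m'})$ of the ring in (2), and $(a+b)^q=A+B$. Therefore
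$$f\les q(k'+m'-1).\leqno(1.2.2)$$
Write $f=qf'$ with $f'$ odd. By the minimality of $f$, the polynomial $(A+B)^{f'-1}\in\F_2[A,B]$ contains a monomial $A^iB^j$ with $i<k'$, $j<m'$. This polynomial is a square, so all its exponents are even. Hence $(A+B)^{f'}$ contains both $A^{i+1}B^j$ and $A^iB^{j+1}$. They must vanish in the quotient, which gives $i=k'-1$, $j=m'-1$. So equality holds in (1.2.2).

If $q\ges2k$, we replace $q$ by the least power of $2$ which is at least $k$. This does not increase the right-hand side $q\lceil m/q\rceil$ of (1.2.2), so equality still holds. We have $q\ne1$, since $f\ne k+m-1$. Finally, the sum in (1.2.1) is equal to $k+m-f+q$. \qed

\head{1.3. Proof of Theorem 2.} Set $j:=c-1-i$ and $N:=\binom{c-1}{i}$. Let $L/\kk$ be any extension, and $p\in X(L)$. The union of the lines of the Grassmannian through $p$ is a cone with vertex $p$ over the Segre variety $\PP^{k-1}\times\PP^{m-1}$. Let $S_p$ be the subcone over a product of linear subspaces $B=\PP^i\times\PP^j$. It is a Schubert variety of dimension $c$ and degree $N$, and its class in $\CH_c(\Gr(k,k{+}m)_L)$ does not depend on $p$. Let $H_1,\dots,H_c$ be the hyperplanes defining $X$. By 1.1, it is enough to show that
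$$H_1\cdots H_c\cdot[S_p]=N[p]\quad\text{in }\CH_0(X_L),\leqno(1.3.1)$$
where we intersect with pseudo-divisors as in \cite[Chapter 2]{Fu}.

Let $\widetilde S\to S_p$ be the blow-up of the vertex, with exceptional divisor $D$ and $\PP^1$-bundle projection $\pi:\widetilde S\to B$. Since $p\in H_l$, the pull-back of $H_l$ is $D+\pi^*H'_l$ for a pseudo-divisor $H'_l$ on $B$. Expand the product of these $c$ sums. The term not involving $D$ is $\pi^*(H'_1\cdots H'_c\cdot[B])$, which vanishes since $\dim B=c-1$. The other terms are supported on $D$. So the left-hand side of (1.3.1) is a multiple of $[p]$, and its degree is $N$. \qed

\head{Remark 1.3.} If $c\les k\circ m$, then $(a+b)^{c-1}\ne0$ in the ring in (2). This means that one of the binomial coefficients in Theorem~2 is odd, so $\Tor(X)$ is odd.

\head{1.4. Pairing with a symbol.} Let $L$ be a field of characteristic not $2$ containing $\sqrt{-1}$, and let $x_1,\dots,x_n\in L^*$. By Elman and Lam \cite{EL}, the symbol $\{x_1,\dots,x_n\}$ vanishes in the mod $2$ Milnor $K$-group $K_n^M(L)/2$ if and only if the Pfister form
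$$\textstyle\sum_{\mu}\,\mu\,z_{\mu}^2\leqno(1.4.1)$$
is isotropic over $L$, where $\mu$ runs over all squarefree monomials in $x_1,\dots,x_n$. The next proposition is a version of Merkurjev's pairing \cite{Me} for an affine scheme. The vanishing at infinity follows the idea of \cite{Sch}, see also \cite{LS}.

\head{Proposition 1.4.} {\it Let $U$ be an affine scheme of finite type over such a field $L$. Let $x_1,\dots,x_n$ be invertible functions on $U$, and let $z_{\mu}$ be functions on $U$ indexed by a set of distinct squarefree monomials $\mu$ in $x_1,\dots,x_n$. Assume that $\sum_{\mu}\mu z_{\mu}^2=1$, and that $\OO(U)$ is integral over the $L$-algebra generated by the $\mu z_{\mu}^2$. Then there is a homomorphism
$$\CH_0(U)\to K_n^M(L)/2$$
sending a closed point $p$ to $N_{L(p)/L}\{x_1(p),\dots,x_n(p)\}$.}
\pf Let $C\subset U$ be an integral closed curve, and $h\in L(C)^*$. We have the reciprocity law
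$$\textstyle\sum_v\,N_{L(v)/L}\,\partial_v\{h,x_1,\dots,x_n\}=0\quad\text{in }K_n^M(L)/2,\leqno(1.4.2)$$
where $v$ runs over the closed points of the proper normal model of $C$, see \cite[Section 2]{Ro}. If $v$ lies over a point of $C$, then the $x_l$ are units at $v$, and the residue is $v(h)\{x_1(v),\dots,x_n(v)\}$. The sum of these terms of (1.4.2) is the image of ${\rm div}(h)$. So we have to show that the other terms vanish.

If $v$ does not lie over $C$, then some $\mu z_{\mu}^2$ has a pole at $v$ by the integrality assumption. By Hensel's lemma, $\mu z_{\mu}^2-1=\mu z'^2$ for a non-zero element $z'$ of the completion $L(C)_v$. The relation $\sum\mu z_{\mu}^2=1$ then shows that (1.4.1) is isotropic over $L(C)_v$. Hence $\{x_1,\dots,x_n\}$ vanishes in $K_n^M(L(C)_v)/2$, and the residue at $v$ is zero. \qed

\sect{2. Degeneration of linear sections}
In 2.1--2.6 we assume $k\ges32$, $m\ges\max(k,4096)$ and $f:=k\circ m<c<k+m$. We fix $q=2^s$, $k'$, $m'$ as in Lemma~1.2, and we work over an algebraic closure $\kappa$ of the Laurent series field $\kk(\!(\lambda)\!)$.

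\head{2.1. Numerical data.} Set $\bar k:=qk'$, $\bar m:=qm'$ and $\rho:=2s+20$.

\head{Lemma 2.1.} {\it We have $\rho\les k$, and there is an integer $n>s$ such that}
$$(2n+1)\rho\les m,\qquad\binom{n-s}{12}\ges\tfrac12\,\bar k\bar m+n.\leqno(2.1.1)$$
\pf We have $\rho\les32$ for $s\les6$, and $\rho\les2^{s-1}<k$ for $s\ges7$. Define $r_{13}:=30$ and $r_{t+1}:=\lceil9r_t/8\rceil$. Then for $t\ges13$
$$\binom{r_t}{12}\ges4^t,\qquad(2r_t+2t+1)(2t+20)\les2^{t-1}.$$
For $t=13$ these read $86493225\ges67108864$ and $4002\les4096$. When $t$ increases by one, the binomial coefficient is multiplied by at least $(9/8)^{12}>4$, and each factor of the product by at most $6/5$.

Choose $t\ges13$ with $2^{t-1}\les m\les2^t$. Then $s\les t$, since $q<2k$. As $2^t$ is a multiple of $q$, we also have $\bar k,\bar m\les2^t$. Put $n:=s+r_t$. The first inequality of (2.1.1) follows. It gives $n\les2^t$, so $\frac12\bar k\bar m+n\les4^t$. \qed

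\head{2.2. A linear space of matrices.} Let $\M$ be the affine space of $\bar k\times\bar m$ matrices $Y$ over $\kappa$, with coordinate ring $\A$. Let $\Lc\subset\A$ be the vector space spanned by the minors of $Y$ of all sizes. Let $\M_0\subset\M$ consist of the matrices supported in the first $k$ rows and the first $m$ columns. We identify $\M_0$ with a standard chart of $\Gr(k,k{+}m)$. The restrictions of the elements of $\Lc$ to $\M_0$ are exactly the equations of hyperplanes in this chart.

A {\it cell} $\si=(I,J)$ is the $2\times2$ submatrix with rows $2I,2I{+}1$ and columns $2J,2J{+}1$. We denote its entries by $Y_{\si}^{00},Y_{\si}^{01},Y_{\si}^{10},Y_{\si}^{11}$. For $1\les b\les2n+1$, set
$$\Cc_b:=\bigl\{(I,\,(b-1)\rho/2+I)\ \big|\ 0\les I<\rho/2\bigr\},$$
and let $\si_b\in\Cc_b$ be the cell with $I=0$. Let $P\subset\M$ be the linear space of the matrices such that, for some $u_1,\dots,u_{2n+1}$, every cell in $\Cc_b$ is equal to
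$$\begin{pmatrix}0&-u_b\\u_b&0\end{pmatrix},$$
and all the other cells vanish. We have $P\subset\M_0$ by Lemma~2.1. Let $\I\subset\A$ be the ideal of $P$. We extend the coordinates of $P$ to $\M$ by $u_b:=(Y_{\si_b}^{10}-Y_{\si_b}^{01})/2$, and write
$$(u_1,\dots,u_{2n+1})=(x_1,\dots,x_n,y_1,\dots,y_n,w).$$

Call a position of the matrix {\it marked} if the entry does not vanish identically on $P$. Each column has at most one marked position. For each $b$, each of the first $\rho$ rows has a marked position with entry $\pm u_b$.

For $j=1,2$, we say that $\varphi\in\A$ is {\it elementary of order} $j$ if $\varphi\in\I^j$ and $\varphi$ is a $\kappa$-linear combination of the $j\times j$ minors of one $4\times4$ submatrix of $Y$.

\head{Lemma 2.2.} {\it Let $h$ be a polynomial in the $u_b$.
\begin{itemize}
\item[\rm(i)] If $\deg h\les\rho$, then $h\in\Lc+\I$.
\item[\rm(ii)] If $\deg h\les\rho-8$ and $\varphi$ is elementary of order $j$, then $h\varphi\in\Lc+\I^{j+1}$.
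\end{itemize}}
\pf We may assume that $h=u_{b_1}\cdots u_{b_d}$. Choose $d$ distinct rows among the first $\rho$, and in the $l$-th of them take the marked position with entry $\pm u_{b_l}$. These positions lie in distinct columns. They define a $d\times d$ submatrix $D$ which, suitably ordered, is diagonal on $P$. So $\det D\equiv\pm h$ mod $\I$, which proves (i).

For (ii), let $A$ be the $4\times4$ submatrix with $\varphi=\varphi(A)$. When choosing the $d$ rows, we avoid the four rows of $A$, and also the rows (at most four) of the marked positions in the columns of $A$. Then $A$ and $D$ have disjoint rows and columns, and are the diagonal blocks of a submatrix
$$\begin{pmatrix}A&B\\C&D\end{pmatrix}$$
in which all the entries of $B$ and $C$ belong to $\I$. In $\varphi$, replace each minor of $A$ by the minor obtained by adjoining all the rows and columns of $D$. By the Schur complement formula, the resulting element of $\Lc$ is
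$$\det D\cdot\varphi(A-BD^{-1}C).$$
After inverting $\det D$, the entries of $BD^{-1}C$ lie in $\I^2$, and the first derivatives of $\varphi$ lie in $\I^{j-1}$. So this element is congruent to $\pm h\varphi$ modulo $\I^{j+1}$. The congruence holds in $\A$ itself, since $\I^{j+1}$ is $\I$-primary and $\det D\notin\I$. \qed
\medskip

We say that $\Phi\in\A$ is {\it admissible of order} $j$ if it is a sum of products $h\varphi$, where $\varphi$ is elementary of order $j$ and $h$ is a monomial of degree at most $2s$ in $x_1,\dots,x_s$. As $2s+12=\rho-8$, we then have
$$\nu\,\Phi\in\Lc+\I^{j+1}\quad\text{for any monomial $\nu$ in the $x_l$ of degree at most $12$.}\leqno(2.2.1)$$

\head{2.3. Normal coordinates.} Set $\Theta:=\{0,1\}^s$ and
$$\A':=\A[e_1,\dots,e_s]/(e_1^2-x_1,\dots,e_s^2-x_s).$$
Each $\psi\in\A'$ is uniquely written as $\sum_{\theta\in\Theta}\psi_{\theta}e^{\theta}$ with $\psi_{\theta}\in\A$, and we call the $\psi_{\theta}$ its {\it components}. The group $\Gamma:=\{\pm1\}^s$ acts $\A$-linearly by $ge_l=g_le_l$. We have
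$$(\psi\cdot g\psi')_0=\textstyle\sum_{\theta\in\Theta}\,g^{\theta}x^{\theta}\psi_{\theta}\psi'_{\theta}.\leqno(2.3.1)$$

For a cell $\si$ and signs $\ep,\ep'$, put
$$\begin{gathered}Y_{\si}(\ep,\ep'):=Y_{\si}^{00}+e_1(\ep Y_{\si}^{10}+\ep'Y_{\si}^{01})+\ep\ep'e_1^2\,Y_{\si}^{11},\\ G_{\si}:=Y_{\si}(1,1),\qquad H_{\si}:=Y_{\si}(1,-1).\end{gathered}$$
These elements lie in $\A+\A e_1$, and we regard them as having two components. A bar will denote the substitution $e_1\mapsto-e_1$. For a cell $\si$ which is not one of the $\si_b$, set
$$H'_{\si}:=\begin{cases}H_{\si}-H_{\si_b}&\text{if }\si\in\Cc_b,\\H_{\si}&\text{if $\si$ lies in no $\Cc_b$.}\end{cases}$$
For the remaining cells we have $H_{\si_b}=\zeta_b+2e_1u_b$ with $\zeta_b:=Y_{\si_b}^{00}-x_1Y_{\si_b}^{11}$. By the definition of $P$,
$$\text{the above coefficients of $1,e_1,e_1^2$ in $G_{\si}$ and $H'_{\si}$ are linear forms in $\I$.}\leqno(2.3.2)$$

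We also divide $Y$ into {\it blocks} $(i,j)$ of size $q\times q$, where $0\les i<k'$, $0\les j<m'$. For $\al\in\Theta$, let $(i,\al)$ denote the row with number $qi+\sum_l2^{l-1}\al_l$, and similarly for the columns. Thus $\al_1$ gives the position inside a cell. Let $\Gamma_+\subset\Gamma$ be the subgroup defined by $g_1=1$. For $g,g'\in\Gamma_+$, set
$$\begin{gathered}Z_{ij}(g,g'):=\textstyle\sum_{\al,\be\in\Theta}\,Y_{(i,\al),(j,\be)}\,(ge)^{\al}(g'e)^{\be},\\ Z_{ij}^g:=Z_{ij}(1,g),\qquad Z_{ij}:=Z_{ij}(1,1).\end{gathered}$$
Let $\Theta'\subset\Theta$ be defined by $\al_1=0$. The cells $\si(\al,\be)$ of the block $(i,j)$ are indexed by $\al,\be\in\Theta'$, and
$$Z_{ij}(g,g')=\textstyle\sum_{\al,\be\in\Theta'}\,G_{\si(\al,\be)}\,(ge)^{\al}(g'e)^{\be}.\leqno(2.3.3)$$

We now define the {\it normal coordinates}. They are grouped in {\it packets} of four types, and all the members of a packet have the same weight:
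$$\begin{array}{cll}
\text{type}&\text{members of the packet}&\text{weight}\\[2pt]
1&\text{the components of }Z_{ij}&\om_0+3+(i+j)^2\\
2&\text{the components of }Z_{ij}^g\quad(g\in\Gamma_+,\ g\ne1)\quad&\om_0+2\\
3&\text{the two components of }H'_{\si}&\om_0+1\\
4&\zeta_b&\om_0
\end{array}$$
The members of a packet $\pk$ are denoted by $z_{\pk,\theta}$, where $\theta$ is the index of the component ($\theta=0$ in type 4), and their weight by $\om_{\pk}$. Let $\om_1$ be the largest weight. We take the integer $\om_0$ so large that
$$\om_0>2,\qquad3\om_0>2\om_1,\quad\text{and hence}\quad2\om_0>\om_1.\leqno(2.3.4)$$
There are $k'm'q/2\les\bar k\bar m/4$ packets of types 1 and 2. There is one packet of type 3 or 4 for each cell. So the number of packets is at most $\bar k\bar m/2$.

Let $\M^{\circ}\subset\M$ be the open subset defined by $x_1\cdots x_n\ne0$.

\head{Lemma 2.3.} {\it The ring $\OO(\M^{\circ})$ is the polynomial ring over $\kappa[x_1^{\pm1},\dots,x_n^{\pm1}]$ in the $y_l$, $w$ and the normal coordinates. The normal coordinates generate $\I\OO(\M^{\circ})$.}
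\pf First regard the $x_l$ appearing as coefficients as independent invertible parameters, so that the $u_b$ and the normal coordinates are linear forms in $Y$. We claim that they form a basis of the linear forms. The components of $G_{\si}$ and $H_{\si}$ are $Y_{\si}^{00}\pm x_1Y_{\si}^{11}$ and $Y_{\si}^{10}\pm Y_{\si}^{01}$, so these form a basis. The components of the $H_{\si}$ can clearly be exchanged for the $u_b$ and the packets of types 3 and 4.

For the $G_{\si}$, fix a block and $\theta\in\Theta$. For each $\be\in\Theta'$, let $\al\in\Theta'$ be determined by $\al_l+\be_l\equiv\theta_l$ mod $2$ for $l\ges2$. By (2.3.3), we have $(Z_{ij}^g)_{\theta}=\sum_{\be\in\Theta'}g^{\be}v_{\be}$, where $v_{\be}$ is a monomial in $x$ times the component of $G_{\si(\al,\be)}$ at $e_1^{\theta_1}$. The matrix $(g^{\be})$ is the character table of $\Gamma_+$, and is invertible. So the components of the $G_{\si}$ can be exchanged for the packets of types 1 and 2. This proves the claim.

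Let $T(x)$ be the invertible matrix of this basis. The morphism $Y\mapsto T(x(Y))Y=(u,z)$ on $\M^{\circ}$ has the inverse $(u,z)\mapsto T(x)^{-1}(u,z)$, because the $x_l$ are among the $u_b$, and the linear forms $u_b$ do not depend on the parameters. Finally, the locus $z=0$ is an integral variety of dimension $2n+1$ containing $P\cap\M^{\circ}$, so the two coincide. \qed
\medskip

We give weight $0$ to $x_l,y_l,w$. We say that a function on $\M^{\circ}$ has {\it weight at least} $\om$ if all its monomials do. The elements of $\I^j$ have weight at least $j\om_0$. By the above proof, the components of the $G_{\si}$ have weight at least $\om_0+2$.

\head{2.4. Diagonalization of minors.} For $0\les d\les k'+m'-2$, set
$$E_d:=\textstyle\sum_{i+j=d}\,Z_{ij}.$$
These elements have $q(k'+m'-1)=f$ components in total, namely
$$E_{d,\theta}=\textstyle\sum_{i+j=d}\ \sum_{\al+\be\equiv\theta\ {\rm mod}\ 2}\ x^{(\al+\be-\theta)/2}\,Y_{(i,\al),(j,\be)}.\leqno(2.4.1)$$
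The function $E_{d,\theta}$ is homogeneous of weight $\om(d):=\om_0+3+d^2$.

We will use the following observation. Suppose that an element of $\A'$ is a sum of terms $e^{\gamma}\varphi$, where $\varphi$ is elementary of order $j$ and $\gamma_l\les4$ for all $l$. Then its components are admissible of order $j$. For instance, the $E_{d,\theta}$ are admissible of order $1$ by (2.3.2) and (2.3.3).

\head{Proposition 2.4.} {\it For each packet $\pk$, there are an admissible polynomial $\Phi_{\pk}$ of order $2$ and constants $c_{\pk,\theta}\in\kappa^*$ such that
$$\Phi_{\pk}=\textstyle\sum_{\theta}\,c_{\pk,\theta}\,x^{\theta}z_{\pk,\theta}^2+\Phi'_{\pk}+\Phi''_{\pk},\leqno(2.4.2)$$
where $\Phi''_{\pk}$ has weight at least $2\om_{\pk}+1$. Here $\Phi'_{\pk}=-\sum_{\theta}x^{\theta}z_{\pk,\theta}E_{i+j,\theta}$ if $\pk$ is the packet of $Z_{ij}$, and $\Phi'_{\pk}=0$ for the packets of types $2,3,4$.}
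\pf We treat the four types in turn.

{\it Type} 1. Put $d:=i+j$. Let $\Phi_{\pk}$ be the component at $\theta=0$ of
$$\textstyle\sum\,(Z_{ij'}Z_{i'j}-Z_{ij}Z_{i'j'})=Z_{ij}^2-Z_{ij}E_d+\sum\,Z_{ij'}Z_{i'j},$$
where both sums run over the blocks $(i',j')\ne(i,j)$ with $i'+j'=d$. With $\delta:=j'-j\ne0$, the components of $Z_{ij'}Z_{i'j}$ have weight
$$\om(d+\delta)+\om(d-\delta)=2\om(d)+2\delta^2.$$
So (2.4.2) follows from (2.3.1), with $c_{\pk,\theta}=1$.

{\it Type} 2. Let $\Phi_{\pk}$ be the component at $\theta=0$ of
$$Z_{ij}(1,g)Z_{ij}(g,1)-Z_{ij}(1,1)Z_{ij}(g,g)=Z_{ij}^g\cdot gZ_{ij}^g-Z_{ij}\cdot gZ_{ij}.$$
The components of the last product have weight at least $2\om_0+6$. So (2.4.2) holds with $c_{\pk,\theta}=g^{\theta}$.

We check admissibility for these two types. Let $G$ be the matrix $(G_{(I,J)})$. By (2.3.3), each difference of two products used above is, up to sign, a determinant $\det(RGR')$. Here $R$ has two rows, $R'$ has two columns, and their entries are $0$ or signed squarefree monomials in $e_2,\dots,e_s$. By the Cauchy--Binet formula, it is a combination of the $2\times2$ minors of $G$, with coefficients of degree at most $4$ in each of $e_2,\dots,e_s$. Now expand a $2\times2$ minor of $G$ as a polynomial of degree at most $4$ in an indeterminate $e_1$. Its coefficients are linear combinations of the $2\times2$ minors of one $4\times4$ submatrix of $Y$, again by the Cauchy--Binet formula. They lie in $\I^2$ by (2.3.2). So the above observation applies.

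{\it Type} 3. For cells $\si=(I,J)$ and $\si'=(I',J')$, put
$$\Delta(\si,\si'):=\det\begin{pmatrix}Y_{(I,J)}(1,-1)&Y_{(I,J')}(1,1)\\Y_{(I',J)}(-1,-1)&Y_{(I',J')}(-1,1)\end{pmatrix}=H_{\si}\overline{H_{\si'}}-G_{(I,J')}\overline{G_{(I',J)}}.$$
If $\si$ lies in no $\Cc_b$, consider $\Delta(\si,\si)$. If $\si\in\Cc_b$, consider
$$\Delta(\si,\si)-\Delta(\si,\si_b)-\Delta(\si_b,\si)+\Delta(\si_b,\si_b).$$
In either case, expand this expression as a polynomial of degree at most $4$ in an indeterminate $e_1$. By the Cauchy--Binet formula, the coefficients are linear combinations of the $2\times2$ minors of one $4\times4$ submatrix of $Y$. The expression is also the sum of $H'_{\si}\overline{H'_{\si}}$ and terms of the form $\pm G_{\si'}\overline{G_{\si''}}$, so the coefficients lie in $\I^2$ by (2.3.2). Hence its component $\Phi_{\pk}$ at $\theta=0$ is admissible. The terms $G_{\si'}\overline{G_{\si''}}$ contribute weight at least $2\om_0+4$. So (2.4.2) follows from (2.3.1), with $c_{\pk,\theta}=\pm1$.

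{\it Type} 4. Write $\si_b=(I,J)$, and choose another cell $(I',J')\in\Cc_b$. Set
$$\Phi_{\pk}:=Y_{(I,J)}^{00}Y_{(I',J')}^{00}-Y_{(I,J')}^{00}Y_{(I',J)}^{00}.$$
This is elementary of order $2$. We have $2Y_{\si}^{00}=(G_{\si})_0+(H_{\si})_0$. Modulo terms of weight at least $\om_0+1$, this is equal to $\zeta_b$ for $\si\in\Cc_b$. It is equal to $0$ for $\si=(I,J')$ and $(I',J)$, since these cells lie in none of the sets $\Cc_{b'}$. So (2.4.2) holds with $c_{\pk,0}=1/4$. \qed

\head{Remark 2.4.} On a matrix of rank one, with $x$ regarded as a parameter, the $E_d$ are the coefficients of the product of two polynomials of degrees less than $k'$ and $m'$ over $\kappa(x)(\sqrt{x_1},\dots,\sqrt{x_s})$. This is the multiplication map mentioned in the introduction.

\head{2.5. Construction of the model.} By (2.1.1), we can choose pairwise distinct squarefree monomials $\nu_{\pk}$ (one for each packet) and $\nu_1,\dots,\nu_n$, all of degree $12$ in $x_{s+1},\dots,x_n$. By (2.2.1) and Lemma~2.2\,(i), there are elements $\ell_{d,\theta},\ell_{\pk},h_1,h_2$ of $\Lc$ such that
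$$\begin{aligned}
\ell_{d,\theta}&\equiv E_{d,\theta}&&\bmod\ \I^2,\\
\ell_{\pk}&\equiv\nu_{\pk}\Phi_{\pk}&&\bmod\ \I^3,\\
h_1&\equiv\textstyle\sum_{l=1}^n\nu_l(x_ly_l-1)^2&&\bmod\ \I,\\
h_2&\equiv\textstyle\lambda\sum_{l=1}^nx_l(1-y_l)^2+w^2-1&&\bmod\ \I.
\end{aligned}$$
Let $F:=\kappa(\!(\tau)\!)$, and put
$$\ell:=\textstyle\sum_{\pk}\tau^{-2\om_{\pk}}\ell_{\pk}+\tau^{-2}h_1+h_2\ \in\ \Lc\otimes_{\kappa}F.$$
Introduce new coordinates by
$$z_{\pk,\theta}=\tau^{\om_{\pk}}\tilde z_{\pk,\theta},\qquad x_ly_l-1=\tau\tilde y_l,$$
and set $\V:={\rm Spec}\ \kappa[\![\tau]\!][x^{\pm1},\tilde y,w,\tilde z]$. By Lemma~2.3, the generic fiber of $\V$ is $\M^{\circ}_F$. The functions on $\M^{\circ}$ are regular on $\V$, and those of weight at least $\om$ are divisible by $\tau^{\om}$.

By (2.3.4), the functions $\tau^{-\om(d)}\ell_{d,\theta}$ are regular on $\V$, and are congruent to $\tau^{-\om(d)}E_{d,\theta}$ modulo $\tau$. By (2.3.4) and Proposition~2.4, the function $\ell$ is regular on $\V$ as well. Modulo $\tau$ and the $\tau^{-\om(d)}\ell_{d,\theta}$, the equation $\ell=0$ becomes
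$$\sum_{\pk,\theta}c_{\pk,\theta}\,\nu_{\pk}x^{\theta}\,\tilde z_{\pk,\theta}^2+\sum_{l=1}^n\nu_l\,\tilde y_l^2+\lambda\sum_{l=1}^nx_l(1-x_l^{-1})^2+w^2=1.\leqno(2.5.1)$$
Let $U$ be the closed subscheme of $\V$ defined by $\tau$, $\ell$ and the $\tau^{-\om(d)}\ell_{d,\theta}$.

Let $L$ be the field obtained from the rational function field $\kappa(x_1,\dots,x_n)$ by adjoining an element $w$ with
$$w^2=1-\lambda\textstyle\sum_{l=1}^nx_l(1-x_l^{-1})^2.\leqno(2.5.2)$$
Let $\xi\in P(L)$ be the point with coordinates $x_l$, $y_l=x_l^{-1}$, $w$. The functions $\ell_{d,\theta},\ell_{\pk},h_1,h_2$ all vanish at $\xi$. So $\xi$ defines an $L[\![\tau]\!]$-point of $\V$ with $\tilde y=\tilde z=0$, whose reduction is a point $\bar\xi\in U(L)$.

\head{Proposition 2.5.} {\it No odd multiple of $[\bar\xi]$ vanishes in $\CH_0(U_L)$.}
\pf The monomials $\nu_{\pk}x^{\theta}$, $\nu_l$, $x_l$, $1$ are squarefree and pairwise distinct, and the constants in (2.5.1) are non-zero squares in $\kappa$. So (2.5.1) has the form $\sum\mu z_{\mu}^2=1$. The algebra generated by its summands contains $x_l+x_l^{-1}$, so $x_l$ and $x_l^{-1}$ are integral over it. The same then holds for $\tilde z_{\pk,\theta}$, $\tilde y_l$ and $w$. Hence Proposition~1.4 applies to $U_L$, and it sends $[\bar\xi]$ to $\{x_1,\dots,x_n\}\in K_n^M(L)/2$.

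It remains to show that the form (1.4.1) is anisotropic over $L$. The $\lambda$-adic valuation of $\kappa$ extends to the Gauss valuation of $\kappa(x)$, which has residue field $\kk(x)$. The right-hand side of (2.5.2) reduces to $1$. So $L$ embeds in the henselization, and the valuation extends to $L$ with the same residue field. An isotropic vector over $L$ would give one over $\kk(x)$ by scaling and reduction. This is impossible: after clearing denominators, the non-zero terms $\mu z_{\mu}^2$ have distinct leading monomials. \qed

\head{2.6. Proof of Theorem 1.} By Theorem~2 and Remark~1.3, the torsion order is finite, and it is odd for $c\les k\circ m$. We have to show that it is even for $f<c<k+m$.

{\it Step} 1: {\it transversality on $\M_0$.} Since $E_{d,\theta}$ is a combination of linear forms in $\I$ with coefficients depending on $x$, the differential of $\ell_{d,\theta}$ at $\xi$ is the linear form (2.4.1) with its coefficients evaluated at $\xi$. These $f$ linear forms involve pairwise disjoint sets of entries. In every block, the number of rows belonging to the first $k$ plus the number of columns belonging to the first $m$ exceeds $q$. Indeed, this is (1.2.1) for the block $(k'-1,m'-1)$, and for the other blocks one number is $q$ and the other is positive. By the pigeonhole principle, each congruence $\al+\be\equiv\theta$ has a solution among these rows and columns. So the $f$ differentials remain linearly independent on $\M_0$.

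They vanish on $P$, and $\dim\M_0/P\ges(k-1)m\ges c$. Hence we can choose $c-f-1$ linear forms in $\I$ which, together with them, are linearly independent on $\M_0$. The differential of $\ell$ at $\xi$ does not vanish on $P$, since $\partial(\ell|_P)/\partial w=2w$. We have thus $c$ elements of $\Lc\otimes F$, namely the $\ell_{d,\theta}$, the new linear forms and $\ell$, which vanish at $\xi$ and have independent differentials on $\M_0$ there.

{\it Step} 2: {\it passage to a generic section.} Add to each of these $c$ elements a linear combination of all the minors of the upper left $k\times m$ submatrix, with coefficients in $\tau^r\kappa[\![\tau]\!]$ that are algebraically independent over $\kappa(\tau)$. We keep the same names for the perturbed elements, and take $r$ sufficiently large. The reductions of $\ell$ and $\tau^{-\om(d)}\ell_{d,\theta}$ on $\V$ are then unchanged. So these functions define a closed subscheme $\U\subset\V$ with special fiber $U$.

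By Step 1 and Newton's form of Hensel's lemma, the $c$ perturbed equations have a common zero $\xi'\in\M_0(L[\![\tau]\!])$ with $\xi'\equiv\xi$ modulo $\tau^{\om_1+1}$, provided that $r$ is large enough. It defines an $L[\![\tau]\!]$-point of $\U$ with reduction $\bar\xi$.

The restrictions of the $c$ equations to $\M_0$ define a linear section $X\subset\Gr(k,k{+}m)_F$. Their coefficients are algebraically independent over $\kk$. By 1.1, it is enough to show that $N:=\Tor(X_{\bar F})$ is even. The open subset $X^{\circ}:=X\cap(\M_0\cap\M^{\circ})_F$ of $X$ is a closed subscheme of $\U_F$, and it contains $\xi'$.

{\it Step} 3: {\it specialization.} Since $X^{\circ}$ is affine and $X$ is projective of positive dimension, there is an $\bar F$-point $p_0$ of $X\setminus X^{\circ}$. This point and a decomposition of $N\Delta_X$ as in 1.1\,(b) are defined over a finite extension of $F$, which has the form $\kappa(\!(\tau')\!)$. Put $L':=L(\!(\tau')\!)$. Then
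$$N([\xi']-[p_0])=0\quad\text{in }\CH_0(X_{L'}).$$
Restricting to $X^{\circ}_{L'}$ and pushing forward, we get $N[\xi']=0$ in $\CH_0(\U_{L'})$.

Now apply the specialization homomorphism $\CH_0(\U_{L'})\to\CH_0(U_L)$ for the base change of $\U$ to $L[\![\tau']\!]$. It exists for any scheme of finite type over a discrete valuation ring, and it sends the generic point of a section to its reduction, see \cite[20.3]{Fu}. We obtain $N[\bar\xi]=0$. So $N$ is even by Proposition~2.5. \qed

\head{2.7. Proofs of Corollaries 1 and 2.} Assume $c\les m$. On the chart of $k\times m$ matrices, the equations of $X$ have degree at most one in the $m$ entries of the last row. For general equations, their linear parts have rank $c$ over the function field of the other rows, since this is an open condition which holds when the equations are $c$ entries of the last row. Hence a general $X$, being irreducible of dimension $km-c$, is birational to an affine space over a rational function field. So it is rational.

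If $c\ges k+m$, then $X$ has a non-zero regular differential form of positive degree, and is not stably rational. If $m$ is a multiple of a power $q\ges k$ of $2$, then $(a+b)^m=(a^q+b^q)^{m/q}=0$ in the ring in (2). So $k\circ m=m$, and Theorem~1 covers the range (1). This proves Corollary~1.

Finally, in the same ring we have
$$(a+b)^{k+m-2}=\tbinom{k+m-2}{k-1}\,a^{k-1}b^{m-1}.$$
Thus $k+m-1>k\circ m$ if and only if this binomial coefficient is even, and Corollary~2 follows from Theorem~1. \qed

\end{document}
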